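# On the typical number of critical points of locally isotropic Gaussian random fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a locally isotropic Gaussian random field on $\mathbb R^N$ in a quadratic potential of strength $\mu$. Below a critical value $\mu_c$, the expected number of critical points grows exponentially in $N$, at a rate found by Fyodorov in 2004. We determine the growth rate for a typical sample, and the typical index of a critical point, as predicted by Lacroix-A-Chez-Toine, Le Doussal and Ros in 2026. The rate is explicit and strictly smaller than that of the expectation. The result holds under two explicit inequalities for the structure function. We verify them for every smooth structure function when $\mu$ is small or close to $\mu_c$. For the logarithmically correlated field, and for an open interval of power laws, we verify them for all $\mu<\mu_c$.

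## 1 Introduction

Random fields with isotropic increments go back to Kolmogorov's work on turbulence [Ko41]. In the Gaussian case, with a quadratic potential added, they describe a particle in a random medium. The number of critical points of such a landscape has been studied through its expectation, which the Kac–Rice formula turns into a random matrix integral. See [Fy04] for isotropic fields, [AZ23] for fields with isotropic increments, [BBM24] for the elastic manifold, and [XYZ23] for exact formulas in fixed dimension.

The goal of this paper is to count the critical points of a typical sample. An exponentially large expectation can be carried by rare samples, so its growth rate (the annealed complexity) is only an upper bound for the typical rate (the quenched complexity). For pure spherical spin glasses, the second moment shows that the annealed count is typical [Su17, SZ21]. When it is not, physicists use the replicated Kac–Rice method [RBBC19, KK23]. With this non-rigorous method, Lacroix-A-Chez-Toine, Le Doussal and Ros [LLR26] recently predicted the quenched complexity of a family of random force fields. We prove their formula in the gradient case, under an explicit condition. We know of no earlier rigorous determination of this rate below the critical mass.

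To state the result, let $X_N$ be a centered Gaussian field on $\mathbb R^N$ with $X_N(0)=0$ and
$$\mathbb E(X_N(x)-X_N(y))^2=ND(|x-y|^2/N),\qquad D(r)=Ar+\int_{(0,\infty)}(1-e^{-rt})\,\nu(dt).\tag{1.1}$$
Such functions form the class $\mathcal D_\infty$ of structure functions admissible in all dimensions. It includes both isotropic and non-isotropic fields.

**Assumption 1 (Smoothness).** $D\in C^\infty[0,\infty)$ and $\nu\ne0$.

Let $\mathrm{Crt}_N$ be the number of critical points of $H_N(x)=X_N(x)+\frac\mu2|x|^2$. Put $\mu_c=\sqrt{-2D''(0)}$ and $J=\mu_c/\mu$. By [Fy04, AZ23], $N^{-1}\log\mathbb E\,\mathrm{Crt}_N$ tends to $0$ for $\mu\ge\mu_c$, and to $\Sigma_{\rm ann}=\frac12(\log J^2-1+J^{-2})$ for $\mu<\mu_c$. Since $\mathrm{Crt}_N\geq1$, only the second case is of interest. There, define $r_*>0$ and $K\in(0,1)$ by
$$D'(0)-D'(r_*)=\tfrac12\mu^2r_*,\qquad K=-2D''(r_*)/\mu^2.$$
Our main result is the convergence, in probability and in $L^1$,
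$$\frac1N\log\mathrm{Crt}_N\longrightarrow\Sigma:=\frac12\Big[\log J^2-\frac{(1+K)(J^2-1)}{J^2+K}\Big]=\Sigma_{\rm ann}-\frac{K(J^2-1)^2}{2J^2(J^2+K)}.\tag{1.2}$$
Theorem 2.4 proves (1.2), and identifies the typical index, under two inequalities in one real variable (Assumption 2). Theorem 3.1 verifies them in the following cases:

- every $D$, for $\mu$ close to $\mu_c$;
- every $D$, for $\mu$ small;
- every $\mu<\mu_c$, for $D'(r)=(1+r)^{-\alpha}$ with $\alpha$ in a neighborhood of $1$.

For instance, for the logarithmically correlated field $D(r)=\log(1+r)$,
$$\frac1N\log\mathrm{Crt}_N\to\frac{\lambda-\tanh\lambda}2,\qquad \frac1N\log\mathbb E\,\mathrm{Crt}_N\to\frac{\lambda-1+e^{-\lambda}}2,\qquad\lambda=\log\frac2{\mu^2}>0.$$
Assumption 2 does not hold for all pairs $(D,\mu)$, and we do not treat the pairs that violate it (see Remark 3.3).

The proof has three ingredients.

1. A normal form separates the field into a deterministic function on $\ell^2$ and a Gaussian remainder. It extends Householder tridiagonalization [DE02] and is close in spirit to [Lu21].
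2. For the upper bound, translation invariance forces the approximate critical points to spread over distance at least $\sqrt{Nr_*/2}$ from any subspace of bounded dimension. A first moment in the normal form then gives the sharp constant. This replaces Guerra's interpolation, whose convexity hypothesis is not available here.
3. For the lower bound, we apply a conditional second moment method on a thin band. Conditioning of this kind is due to Bolthausen [Bo18], and the use of bands follows Subag [Su18].

Section 2 proves (1.2), and Section 3 verifies Assumption 2.

## 2 The quenched complexity of Gaussian fields on $\mathbb R^N$

Throughout, $\mu<\mu_c$ and Assumption 1 holds. Constants $c,C>0$ do not depend on $N$, and "w.h.p." means with probability tending to one.

### 2.1 A normal form for the field

We work with $H(x)=2H_N(\sqrt{Nr_*/2}\,x)/(\mu Nr_*)=X(x)+|x|^2/2$. Put
$$F_0(r)=-\frac{2D(r_*r)}{(\mu r_*)^2},\qquad F_j=(-1)^jF_0^{(j)},\qquad v(r)=F_1(0)-F_1(r).$$
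For $j\ge1$ the $F_j$ are completely monotone. The function $v$ is strictly concave, and $v(1)=1$, $F_2(0)=J^2$, $F_2(1)=K$.

Extend $X$ to a field $X(x,z)$ on $\mathbb R^N\times\mathbb R_+$ with covariance
$$\frac1N\Big[F_0\Big(\frac{|x-x'|^2+z+z'}2\Big)-F_0\Big(\frac{|x|^2+z}2\Big)-F_0\Big(\frac{|x'|^2+z'}2\Big)\Big].$$
This damps each component in (1.1) exponentially in $z$. Set $T(x)=2\partial_zX(x,0)$. The pair $(\nabla X,T)$ is stationary. With $r=|x-x'|^2/2$,
$$\begin{aligned}&N\,\mathrm{Cov}\big(\theta T(x)+\hat x\cdot\nabla X(x),\ \theta'T(x')+\hat x'\cdot\nabla X(x')\big)\\&\qquad=F_2(r)\big(\theta+\hat x\cdot(x-x')\big)\big(\theta'+\hat x'\cdot(x'-x)\big)+F_1(r)\,\hat x\cdot\hat x'.\end{aligned}\tag{2.1}$$
At a fixed point, $\nabla X$, $T$ and $W=\nabla^2X-T\,I$ are independent, and $W$ is a GOE matrix with limiting spectrum $[-2J,2J]$. This is the decomposition into a GOE matrix and a scalar matrix used in [XYZ23].

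We use three standard facts. First, if $(\xi,\tau)$ is Gaussian and $\xi$ has a nondegenerate covariance matrix $\mathsf C$, then
$$p_\xi(0)\,\mathbb E[e^\tau\mid\xi=0]=\det(2\pi\mathsf C)^{-1/2}\min_a\mathbb Ee^{\tau+a\cdot\xi}.\tag{2.2}$$
Second, on a fixed ball, $|T|$ and the norms $\|\nabla^jX\|$, $j\le3$, are at most $C+t$ with probability $1-e^{-cNt^2}$. This follows from the Sudakov–Fernique and Borell–TIS inequalities, and it also holds for orthogonal projections of $X$. Third, the Wasserstein distance between the spectral measure of $W$ and the semicircle law exceeds a fixed $\delta>0$ with probability at most $e^{-cN^2}$ [AGZ10].

Write $x=(u,y)\in\mathbb R^n\times\mathbb R^{N-n}$. Expanding the covariance in powers of $y\cdot y'$ gives an orthogonal decomposition $X=\sum_jX^{(j)}$. The part $X^{(j)}$ is homogeneous of degree $j$ in $y$ at fixed $|y|^2+z$. For $j\ge1$ its covariance is
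$$\frac{(y\cdot y')^j}{Nj!}F_j\Big(\frac{|u-u'|^2+|y|^2+z+|y'|^2+z'}2\Big).$$

Let $\mathcal K$ be the Hilbert space spanned by vectors $\Psi(u,\rho)$, for $u\in\ell^2$ and $\rho\ge0$, with
$$\langle\Psi(u,\rho),\Psi(u',\rho')\rangle=F_1\big((|u-u'|^2+\rho+\rho')/2\big).$$
Let $\mathcal K_n$ be the closed span of those with $u\in\mathbb R^n$, and let $P_n$ project $\ell^2$ onto $\mathbb R^n$. For $f\in\mathcal K_n$, the function $f(u,\rho)=\langle f,\Psi(u,\rho)\rangle$ equals $f(P_nu,\rho+|P_n^\perp u|^2)$.

The union of the $\mathcal K_n$ is dense, $\mathcal K_0\neq0$ and $\dim\mathcal K_1=\infty$. By Gram–Schmidt, $\mathcal K$ therefore has an orthonormal basis with $f_j\in\mathcal K_{j-1}$. We use it to identify $\mathcal K$ with $\ell^2$. Put $\dot\Psi=2\partial_\rho\Psi$ and $S=D_u\Psi$. Differentiating the kernel gives, at $(u,\rho)$,
$$|\dot\Psi|^2=F_3(\rho),\quad\langle\dot\Psi,\Psi\rangle=-F_2(\rho),\quad S^*S=F_2(\rho)I,\quad S^*\Psi=S^*\dot\Psi=0.\tag{2.3}$$

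**Lemma 2.1.** For $n<N$ there is a random orthogonal matrix $O_n$ such that $X(O_nx,z)$ has the law of
$$\langle u,\Psi(u,|y|^2+z)\rangle+\tilde X^{(0)}+\tilde X^{(1)}+X^{(\ge2)}.$$
The three random terms are independent. The term $\tilde X^{(0)}$ is a function of $(u,|y|^2+z)$ whose $C^3$ norm on compact sets is $O(N^{-1/2})$ in probability. The term $\tilde X^{(1)}$ is centered Gaussian with covariance $N^{-1}(y\cdot y')\langle P_n^\perp\Psi,P_n^\perp\Psi'\rangle$. For $m<n$, the first $m$ columns of $O_n$ are those of $O_m$.

*Proof.* Consider the decomposition by degree with $n=j-1$. It shows that the functions $x_if_j(x,z)$, $j\le i\le N$, are orthonormal in the Cameron–Martin space of $\sqrt NX$. Let $V_j$ be their span. The $V_j$ are mutually orthogonal. Indeed, for $j<j'$ and the decomposition at $j'-1$, the function $x_if_j$ has degree $0$ if $i<j'$, and for $i\ge j'$ we use $f_j\perp f_{j'}$.

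Rotations of the coordinates $j,\dots,N$ preserve $V_1,\dots,V_j$, and they fix $x_if_i$ for $i<j$. Hence they preserve the Gaussian law on $(V_1\oplus\dots\oplus V_j)^\perp$. For $j=1,\dots,n$ in turn, apply such a rotation to bring the component in $V_j$ to $\chi_{N-j+1}\,x_jf_j$. The $\chi$ variables are independent of each other and of the component orthogonal to all the $V_j$.

That component is obtained from $X$ by deleting finitely many modes of degree $0$, together with the modes $y_if_j$, $j\le n$, of degree $1$. After multiplication by $\sqrt N$, its degree $0$ part has a law independent of $N$. We include the errors $(\chi_{N-j+1}/\sqrt N-1)u_jf_j$ in $\tilde X^{(0)}$. ∎

Define $\mathsf T(u,\rho)=\langle u,\dot\Psi\rangle$ and $\mathsf g(u,\rho)=u+\Psi+S^*u$. In the normal form, consider
$$\mathcal L=\theta T(x)+w\cdot\nabla_uH(x)+\hat y\cdot\nabla_yH(x),\qquad \rho=|y|^2,\quad s=\hat y\cdot y,\quad\phi=\theta+s.$$

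**Lemma 2.2.**

(a) The deterministic part of $\mathcal L$ is $\phi\mathsf T+\langle w,\mathsf g\rangle+s$.

(b) The part of degree $1$ vanishes if $\Psi,\dot\Psi,Sw\in\mathbb R^n$. If $\hat y=sy/\rho$, its variance is $N^{-1}\rho\,|P_n^\perp(\phi\dot\Psi+Sw+s\Psi/\rho)|^2$.

(c) Define $\mathcal L'$ in the same way at $(u,y')$, with the same $\theta,w,\rho,s$. Suppose that $y\cdot y'=q$ and $\hat y\cdot y'=\hat y'\cdot y=b$, and write $F_j=F_j(\rho)$. Then $N$ times the covariance of the parts of degree $\ge2$ is
$$[F_2(\rho-q)-F_2](\phi-b)^2+F_2b^2-qF_3\phi^2+[F_1(\rho-q)-F_1](\hat y\cdot\hat y'+|w|^2)-qF_2|w|^2.$$

*Proof.* Parts (a) and (b) follow by differentiation. For (c), subtract from (2.1) the contributions of degrees $0$ and $1$ in the original field. By (2.3), these are $F_2\phi^2+F_1|w|^2$ and $q(F_3\phi^2+F_2|w|^2)-2F_2\phi b+F_1\,\hat y\cdot\hat y'$. ∎

**Lemma 2.3.** Fix $k\geq1$, and let $x,x'$ range over a bounded set with $|y|,|y'|\ge\frac12$. For the field $\sqrt NX^{(>k)}$:

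- the gradient at $x$ has covariance at least $cI$;
- the pair of gradients at $x,x'$ has covariance at least $c|x-x'|^6I$;
- given the gradient at $x$, the covariance of the Hessian is at least $c$ times that of a GOE matrix with entries of order one.

*Proof.* Write $F_2(r)=\int t^2e^{-tr}\tilde\nu(dt)$. Choose a compact $I\subset(0,\infty)$ of positive measure, and put $g(\xi)=\int_Ie^{-t|\xi|^2/2}\tilde\nu(dt)$. Let $P$ be a polynomial of bounded degree whose monomials all have degree $>k$ in the last $N-n$ variables. Then $gP$ lies in the Cameron–Martin space, with norm at most $C$ times the Hilbert–Schmidt norm of the coefficients of $P$.

Take $P(\xi)$ to be $((0,y)\cdot\xi)^{k+1}$ times one of
$$a\cdot(\xi-x),\qquad\big((\xi-x')\cdot(x-x')\big)^2\,a\cdot(\xi-x),\qquad(\xi-x)^{\mathsf T}B(\xi-x).$$
These realize, respectively, any gradient at $x$; any gradient at $x$ with zero gradient at $x'$; and any Hessian with zero gradient. The norms needed are at most $C$, $C|x-x'|^{-3}$ and $C$ times the norm of the data. The claims follow by duality. ∎

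### 2.2 The stability condition

For $a>0$ and $0\le k<1$, set
$$\sigma(a,k)=\frac{a-1}{a+k},\qquad G(a,k)=\tfrac12\big[\log a-(1+k)\sigma(a,k)\big].$$
We abbreviate
$$\gamma=1-K,\qquad L=F_3(1),\qquad p=\sigma(J^2,K),\qquad\theta_*=1-p.$$
Then $\Sigma=G(J^2,K)$.

We have $\partial_aG=\frac{(a-1)(a-k^2)}{2a(a+k)^2}$, and $G=\frac12\sum_{j\ge2}(1-(-k)^j)\sigma^j/j$ for $a\ge1$. Hence
$$G\ge\frac{1-k^2}4\sigma^2\quad(a\ge1),\qquad G\ge\frac{(1-k)(1-a)^2}{4(1+k)^2}\quad(k\le a\le1).\tag{2.4}$$
In particular $\Sigma>0$.

The function $\psi(q)=F_1(1-q)-F_1(1)$ is a power series with positive coefficients. It satisfies $\psi(1)=1$, $\psi'(0)=K$, $\psi''(0)=L$ and $\psi'(1)=J^2$. Put
$$\psi_2=\psi-Kq,\qquad a_\pm=\frac{1\pm\psi}{1\pm q},\qquad\sigma_\pm=\sigma(a_\pm,K),\qquad\bar\sigma=\frac{\sigma_++\sigma_-}2,$$
$$\mathcal E(q)=-G(a_+,K)-G(a_-,K)+(\psi'-K)(p-\sigma_-)^2-L\big[\bar\sigma^2+q(p-\bar\sigma)^2\big]+\frac{Lp^2\psi_2}{\gamma+\psi_2}.$$
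For $\rho$ with $F_2(\rho)<1$, put
$$K_\rho=F_2(\rho),\quad a_\rho=\frac{v(\rho)}\rho,\quad\sigma_\rho=\sigma(a_\rho,K_\rho),\quad\Lambda_\rho=F_3(\rho)\frac{\rho-v(\rho)}{1-K_\rho},\quad\Delta_\rho=K-K_\rho-\Lambda_\rho.$$
For $\rho\ge1$ we have $K_\rho\le a_\rho\le1$, and $G(a_\rho,K_\rho)\to\infty$ as $\rho\to\infty$.

**Assumption 2 (Stability).**

(A) There is $c>0$ such that $\mathcal E(q)\le-cq^2$ for $0\le q\le1$.

(B) For all $\rho>1$,
$$\frac{J^2-1}{J^2+K_\rho+\Lambda_\rho}\big(p\Delta_\rho-2\Lambda_\rho|\sigma_\rho|\big)<2G(a_\rho,K_\rho).$$

**Theorem 2.4.** Under Assumptions 1 and 2, the limit (1.2) holds in probability and in $L^1$. Moreover, let
$$\zeta=\frac{J(1+K)}{J^2+K},\qquad\kappa=\frac1\pi\big(\arccos\zeta-\zeta\sqrt{1-\zeta^2}\big).$$
For every $\eta>0$ there is $c>0$ such that, w.h.p., at most a fraction $e^{-cN}$ of the critical points have index outside $[N(\kappa-\eta),N(\kappa+\eta)]$.

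The upper bound uses only (B), and the lower bound only (A). Since $\mathrm{Crt}_N\ge1$ and $\mathbb E\,\mathrm{Crt}_N\le e^{CN}$, convergence in probability implies convergence in $L^1$.

Let $\Phi(m)$ be the integral of $\log|m+\cdot|$ against the semicircle law on $[-2J,2J]$. We recall that
$$\Phi(m)\le\frac{m^2}{4J^2}+\log J-\frac12,\quad\text{with equality for }|m|\le2J.\tag{2.5}$$
We put $m_*=2J^2\theta_*=2J\zeta$. It lies in $(0,2J)$, because $(J-1)(J-K)>0$.

### 2.3 The upper bound

Let $\varphi_\epsilon$ be the density of $\mathcal N(0,\epsilon I/N)$. Define
$$Z_\epsilon(\theta)=\int\varphi_\epsilon(\nabla H(x))\,e^{N\theta T(x)}dx,$$
$$\mathcal P(\rho,\theta)=\tfrac12J^2\theta^2-\tfrac12K_\rho(1-\theta)^2-\tfrac12\Lambda_\rho(1-\theta-\sigma_\rho)^2-G(a_\rho,K_\rho).$$
We will bound $N^{-1}\log Z_\epsilon(\theta)$ by the supremum of $\mathcal P$ over $\rho\ge1$. The main point is to exclude $\rho<1$.

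For this we perturb the integrand to $e^{\mathcal H(x)}$, where
$$\mathcal H(x)=\log\varphi_\epsilon(\nabla H(x))+N\theta T(x)+N\lambda\,\mathbf e\cdot x+N^{1/3}\sum_{k\ge1}2^{-k}\omega_kU_k(x).$$
Here $\mathbf e\sim\mathcal N(0,I/N)$, and $U_k$ is a centered Gaussian field with covariance $e^{-k|x-x'|^2/2}$. These are independent of each other and of $X$. The parameters range over $\omega_k\in[1,2]$ and $\lambda\in[\lambda_0,2\lambda_0]$, with $\lambda_0>0$ small.

Let $\tilde Z=\int e^{\mathcal H}$. We write $\langle\cdot\rangle$ for the Gibbs average over independent replicas $x^l$, and put $r_{ll'}=|x^l-x^{l'}|^2/2$ and $\hat x=-\nabla H(x)/\epsilon$. Note that
$$\mathbb Ee^{\mathcal H(x)}=\varphi_{F_1(0)+\epsilon}(x)\exp\big(\tfrac N2(J^2\theta^2+\lambda^2|x|^2)+O(N^{2/3})\big).\tag{2.6}$$

In the same way, $\mathbb E\int e^{\mathcal H+cN(|x|^2+|\hat x|^2)}\le e^{CN}$ for small $c$. Jensen's inequality with reference density $\varphi_1$ bounds $-N^{-1}\log\tilde Z$ from above by a variable with bounded moments of every order. Therefore all moments of $|x|$ and $|\hat x|$ under $\mathbb E\langle\cdot\rangle$ are bounded in $N$. The Gaussian Poincaré inequality and (2.1) then give
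$$\mathrm{Var}\log\tilde Z\le CN\,\mathbb E\langle1+|x|^2+|\hat x|^2\rangle\le CN.\tag{2.7}$$
This holds uniformly for $\omega_k\in[0,3]$ and $\lambda\in[0,2\lambda_0]$, so it includes $Z_\epsilon(\theta)$.

**Lemma 2.5.** Every sequence of dimensions has a subsequence, and a choice of $\lambda$ and $(\omega_k)$ depending on $N$, such that for every $m$
$$\liminf\mathbb E\big\langle\mathbf 1\{r_{ll'}>1\text{ for all }l<l'\le m\}\big\rangle>0.$$

*Proof.* We use the Ghirlanda–Guerra identities for the overlap $e^{-r_{ll'}}$. By [Pa13, Theorem 3.2], they hold asymptotically, on average over $(\omega_k)$, when the fluctuations of $\log\tilde Z$ are of smaller order than the variance $N^{2/3}$ of the perturbation. The proof there uses only this concentration and the constancy of the self-overlap, so it applies by (2.7).

Also, $N\,\mathbb E\langle(\mathbf e\cdot x-\langle\mathbf e\cdot x\rangle)^2\rangle$ is the $\lambda$-derivative of the bounded quantity $\mathbb E\langle\mathbf e\cdot x\rangle$. Averaging over $\lambda$ and $(\omega_k)$, we can therefore choose the parameters and a subsequence so that:

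- $\mathbf e\cdot(x^1-x^2)\to0$ in probability;
- the array $(r_{ll'})$ converges in law;
- in the limit, the law of $r_{1,m+1}$ given $(r_{ll'})_{l,l'\le m}$ is $\frac1m\mathrm{Law}(r_{12})+\frac1m\sum_{l=2}^m\delta_{r_{1l}}$.

Next, let $\tilde Z(\tau)$ be $\tilde Z$ with $\nabla H$ replaced by $\nabla H-\tau\mathbf e$. Substitute $x\mapsto x+\tau\mathbf e$ and use stationarity. This shows that $\log\tilde Z(\tau)-N\lambda\tau|\mathbf e|^2$ has the law of $\log\tilde Z$. By (2.7), for each $\tau$,
$$\frac1N\log\langle e^{-N\tau\mathbf e\cdot\hat x}\rangle=\frac1N\log\frac{\tilde Z(\tau)}{\tilde Z}+\frac{\tau^2|\mathbf e|^2}{2\epsilon}=\lambda\tau+\frac{\tau^2}{2\epsilon}+o(1)$$
in probability. Taking $\tau$ small and of either sign gives $\mathbf e\cdot\hat x+\lambda\to0$ in probability.

Gaussian integration by parts in $\mathbf e$ gives $\mathbb E\langle\mathbf e\cdot x\rangle=\lambda\mathbb E\langle r_{12}\rangle$. Integration by parts in $X$, using (2.1), gives
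$$\begin{aligned}\mathbb E\langle\mathbf e\cdot\nabla X(x^1)\rangle&=\mathbb E\big\langle F_1(0)\,\mathbf e\cdot\hat x^1-F_1(r_{12})\,\mathbf e\cdot\hat x^2-F_2(r_{12})\,\mathbf e\cdot(x^1-x^2)\,\big(\theta+\hat x^2\cdot(x^2-x^1)\big)\big\rangle\\&=-\lambda\,\mathbb E\langle v(r_{12})\rangle+o(1).\end{aligned}$$
Since $x+\nabla X(x)=-\epsilon\hat x$, we obtain
$$\mathbb E\langle r_{12}-v(r_{12})\rangle\to\epsilon.\tag{2.8}$$
But $r\le v(r)$ on $[0,1]$. So the limiting array has $\pi_0:=\mathbb P(r_{12}>1)>0$.

We finish as in Talagrand's positivity principle (see [Pa07]). Let $A_m$ be the event in the statement, for the limiting array. For each $l\le m$, the identities give $\mathbb P(A_m,\,r_{l,m+1}\le1)=\frac{1-\pi_0}m\mathbb P(A_m)$. A union bound yields $\mathbb P(A_{m+1})\ge\pi_0\mathbb P(A_m)$. As $A_m$ is open, the lemma follows. ∎

**Lemma 2.6.** For every $\theta\in\mathbb R$ and $\eta>0$, and all small enough $\epsilon$, w.h.p.
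$$N^{-1}\log Z_\epsilon(\theta)\le\sup_{\rho\ge1}\mathcal P(\rho,\theta)+\eta.$$

*Proof.* By (2.6) there is $R$, independent of small $\epsilon$ and $\lambda_0$, such that $\mathbb E\int_{|x|>R}e^{\mathcal H}\le e^{N\mathcal P(1,\theta)}$. Take $\delta>0$ small, so that $K_{1-\delta}<1$.

By (2.3), $\Xi=(1+S)^{-1}\dot\Psi$ is defined for $\rho\ge1-\delta$. Both $\Psi$ and $\Xi$ are Lipschitz in $u$, uniformly in $\rho$. By compactness we can choose $n_1<\dots<n_M$, with $M>1+R^2/\delta^2$, such that
$$|P_{n_{l+1}}^\perp\Psi|+|P_{n_{l+1}}^\perp\Xi|\le\delta\qquad\text{for }u\in\mathbb R^{n_l},\ |u|\le R,\ 1-\delta\le\rho\le R^2.$$
Let $E$ be the span of the first $n_M$ columns of $O_{n_M}$, and set
$$\Omega=\{|x|>R\}\cup\{\mathrm{dist}(x,E)^2\ge1-\delta\}.$$

*The set $\Omega$ has non-negligible Gibbs mass.* Cover the ball of radius $R$ in $E$ by boundedly many cells of diameter $\sqrt\delta$. Suppose that two points of $\Omega^c$ project into the same cell and have $r_{12}>1$. Then their components orthogonal to $E$ have inner product below $-\delta/2$. At most $1+2/\delta$ vectors in the unit ball have this property pairwise.

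So $\Omega^c$ contains only a bounded number of points with pairwise $r_{ll'}>1$. By Lemma 2.5, along a subsequence, $\tilde Z\le C\int_\Omega e^{\mathcal H}$ with probability at least $c$.

*A first moment on $\Omega$.* Let $x\in\Omega$ with $|x|\le R$. In the rotated coordinates, some block $(n_l,n_{l+1}]$ of $x$ has norm at most $\delta$. Fix $l$, use Lemma 2.1 with $n=n_{l+1}$, and condition on a typical $\tilde X^{(0)}$. For such $x=(u,y)$ we have $\rho\ge1-\delta$ and $|P_n^\perp\Psi|+|P_n^\perp\Xi|\le C\delta$.

Apply (2.2) to $\nabla H(x)$ plus an independent vector of density $\varphi_\epsilon$. Use the multipliers
$$s=\sigma_\rho-1,\qquad\hat y=sy/\rho,\qquad w=P_n\tilde w,\qquad\tilde w=-\phi\,\Xi.$$
Then $\tilde w=-(\phi\dot\Psi+S\tilde w)$, and (2.3) gives
$$\phi\mathsf T+\langle\tilde w,\mathsf g\rangle=\phi K_\rho,\qquad|\tilde w|^2=\frac{\phi^2F_3(\rho)}{1-K_\rho}.$$
By Lemma 2.2(b), the part of degree $1$ has variance $O(\delta^2/N)$. The variance of the gradient is at least $v(\rho)/N$ in all but $n+1$ directions, and at least $\epsilon/N$ in the others.

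Now use Lemma 2.2(c) with $y'=y$, and integrate over the direction of $y$. The exponential rate at $(u,\rho)$ is at most
$$\tfrac12-\tfrac12\log a_\rho+\phi K_\rho+s+\tfrac12\big[(J^2-K_\rho)\theta^2+(a_\rho+K_\rho)s^2-\Lambda_\rho\phi^2\big]+C(\delta+\epsilon+\lambda_0^2).$$
The main term equals $\mathcal P(\rho,\theta)$, and $C$ depends only on $R$, $\theta$ and the model. By Markov's inequality and continuity of $\mathcal P$, w.h.p.
$$N^{-1}\log\int_\Omega e^{\mathcal H}\le\sup_{\rho\geq1}\mathcal P(\rho,\theta)+\eta/2,$$
provided that $\delta,\epsilon,\lambda_0$ are small.

Together with (2.7), the two steps give the same bound for $N^{-1}\mathbb E\log\tilde Z$ along the subsequence, up to $o(1)$. Jensen's inequality gives $\mathbb E\log Z_\epsilon\le\mathbb E\log\tilde Z$. The initial sequence was arbitrary, so (2.7) completes the proof. ∎

*Proof of Theorem 2.4: the upper bound and the index.* Call $x$ regular if the spectral measure of $W(x)$ is within Wasserstein distance $\delta^2$ of the semicircle law. By the Kac–Rice formula and Cauchy–Schwarz, the expected number of irregular critical points is at most $C^Ne^{-cN^2}$. At a regular point, comparison with $\log|\cdot+i\delta|$ gives
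$$\log|\det\nabla^2H|\le N\big(\Phi(1+T)+C\delta\big).$$

Let $I$ be either $\mathbb R$ or $\{\theta:|\theta-\theta_*|\ge\eta\}$. Let $\mathcal N(h)$ count the regular solutions of $\nabla H(x)=h$ with $1+T(x)\in2J^2I$. By stationarity, the law of $\mathcal N(h)$ does not depend on $h$. If $h$ is independent of $X$ with density $\varphi_\epsilon$, then w.h.p. $\mathcal N(h)\le N\int\mathcal N\varphi_\epsilon$, by Markov's inequality. The area formula and (2.5) give
$$\int\mathcal N\varphi_\epsilon\le C\sqrt Ne^{C\delta N}\int_Ie^{N(\theta-J^2\theta^2+\log J-1/2)}Z_\epsilon(\theta)\,d\theta.$$

Large $|\theta|$ are negligible, because $\mathbb EZ_\epsilon(\theta)=e^{NJ^2\theta^2/2}$. For bounded $\theta$, apply Lemma 2.6 on a fine grid and use the convexity of $\log Z_\epsilon$. The growth rate of $\mathcal N(0)$ is thus at most $C\delta$ plus the supremum, over $\theta\in I$ and $\rho\ge1$, of
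$$\mathcal T(\rho,\theta)=\mathcal P(\rho,\theta)+\theta-J^2\theta^2+\log J-\tfrac12.$$

With $t=1-\theta$,
$$2(\mathcal T-\Sigma)=\Delta_\rho t^2-2\Lambda_\rho|\sigma_\rho|t-\Lambda_\rho\sigma_\rho^2-(J^2+K)(t-p)^2-2G(a_\rho,K_\rho).$$
The maximum over $t$ is at most the left side of (B) minus its right side. Hence $\mathcal T\le\Sigma$, with equality only at $(1,\theta_*)$. Moreover $\mathcal T\to-\infty$ at infinity.

The choice $I=\mathbb R$ gives the upper bound in (1.2). The other choice shows that the critical points with $1+T$ away from $m_*$ have growth rate strictly below $\Sigma$. A regular point with $1+T$ near $m_*$ has index near $\kappa N$. So the statement on the index follows from the lower bound, which we prove next. ∎

### 2.4 The lower bound

We first find the center around which the critical points lie. Put $d=p^2L/\gamma$.

**Lemma 2.7.** Under (A), there is $u^*\in\ell^2$ with $\mathsf T(u^*,1)=K-pL$ and $|\mathsf g(u^*,1)|^2=\gamma^2d$.

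*Proof.* Fix $\rho=1$. On the set $|w|^2=d$, consider the map
$$(u,w)\mapsto(A-\Psi,-A),\qquad A=-p\dot\Psi+Sw.$$
By (2.3), $|A|^2=p^2L+Kd=d$, so the set is preserved. At a fixed point, $\mathsf T=\langle A-\Psi,\dot\Psi\rangle=K-pL$ and $\mathsf g=A+S^*A=-\gamma w$. It therefore suffices to show that the iterates converge.

Set $\beta=pL$, $\Gamma=p^2F_4(1)+Ld$ and $\Gamma_\perp=\Gamma-\beta^2/K$. By Cauchy–Schwarz, $\Gamma_\perp\ge0$. The coefficient of $q^2$ in $\mathcal E$ is $\frac\Gamma2-\frac{\gamma^3+4\beta\gamma}{2(1+K)}$. So (A) gives
$$(1+K)\Gamma<\gamma^3+4\beta\gamma.\tag{2.9}$$

Let $(u,w)$ and $(u',w')$ be consecutive iterates, with differences $(\xi,\eta)$. Put $\iota=\langle w+w',\xi\rangle$. After the first step $\langle u,w\rangle$ is constant, so $\iota=\langle w',u\rangle-\langle w,u'\rangle$. Its next value is
$$\langle A',\Psi\rangle-\langle A,\Psi'\rangle=F_2(1+|\xi|^2/2)\,\iota.$$
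Thus $\iota$ decays at least like $K^k$.

Along the segment $(u_t,w_t)$ joining the two iterates, the derivative of $\Psi$ is $S\xi$. Differentiating the kernel shows that the derivative of $A$ is $S\eta+\frac\beta KS\xi+\mathcal B_t$. Here $\mathcal B_t$ is orthogonal to the range of $S$, and
$$|\mathcal B_t|^2=\big(\Gamma_\perp-Lt(1-t)|\eta|^2\big)|\xi|^2+2L\langle w_t,\xi\rangle^2.$$
Since $\int_0^1\langle w_t,\xi\rangle^2dt=\iota^2/4+\langle\eta,\xi\rangle^2/12$, we get $\int_0^1|\mathcal B_t|^2dt\le\Gamma_\perp|\xi|^2+L\iota^2/2$.

By Jensen's inequality, the $2\times2$ Gram matrices $Q_k$ of $(\xi,\eta)$ satisfy $Q_{k+1}\preceq\mathcal M(Q_k)+CK^{2k}I$, where
$$\mathcal M(Q)=KBQB^{\mathsf T}+\Gamma_\perp Q_{11}\mathbf v\mathbf v^{\mathsf T},\qquad B=\begin{pmatrix}\beta/K-1&1\\-\beta/K&-1\end{pmatrix},\qquad\mathbf v=\begin{pmatrix}1\\-1\end{pmatrix}.$$
We have $\det B=1$ and $\mathrm{tr}B=\mathfrak t:=\beta/K-2$. Also $(1+K)^2-K\mathfrak t^2=\gamma^2+4\beta-\beta^2/K$, so (2.9) implies
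$$0\le(1+K)\Gamma_\perp<\gamma\big((1+K)^2-K\mathfrak t^2\big).$$
Hence $Q^*=\sum_jK^j(B^j\mathbf v)(B^j\mathbf v)^{\mathsf T}$ converges.

The first coordinates $x_j$ of $B^j\mathbf v$ satisfy $x_0=1$, $x_1=\mathfrak t$ and $x_{j+1}=\mathfrak tx_j-x_{j-1}$. This gives
$$Q_{11}^*=\frac{1+K}{\gamma((1+K)^2-K\mathfrak t^2)},\qquad\text{so that}\qquad\Gamma_\perp Q^*_{11}<1.$$
As $\mathcal M(Q^*)=Q^*-(1-\Gamma_\perp Q_{11}^*)\mathbf v\mathbf v^{\mathsf T}$, the series $\sum_j\mathcal M^j(\mathbf v\mathbf v^{\mathsf T})$ converges. Since $B\mathbf v$ is not parallel to $\mathbf v$, the series $\sum_j\mathcal M^j(I)$ converges too. So $\mathcal M$ has spectral radius less than $1$, and $Q_k$ decays geometrically. ∎

*Proof of Theorem 2.4: the lower bound.* Fix a small $\delta>0$, and let $\theta=\theta_*$.

*Step 1: a weighted count.* Choose $u_0=P_{n_0}u^*$ within $\delta$ of $u^*$. Then $\mathsf T_0=\mathsf T(u_0,1)$ and $|\mathsf g_0|^2=|\mathsf g(u_0,1)|^2$ are within $O(\delta)$ of the values in Lemma 2.7. Both depend only on $f_1,\dots,f_{n_0}$.

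We may therefore choose the later basis vectors afresh, with all quantities evaluated at $(u_0,1)$. Choose $f_{n_0+1}\in\mathcal K_{n_0}$ so that $\Psi\in\mathbb R^{n_0+1}$. Then also $\mathsf g_0\in\mathbb R^{n_0+1}$. Next choose $f_{n_0+2},\dots,f_n\in\mathcal K_{n_0+1}$ so that $\dot\Psi\in\mathbb R^n$ and $S\,\mathbb R^{n_0+1}\subset\mathbb R^n$. By Lemma 2.2(b), the part of degree $1$ of $\mathcal L$ vanishes whenever $w\in\mathbb R^{n_0+1}$.

We work in the normal form, conditionally on $\tilde X^{(0)}$. We may assume that its $C^3$ norm on the relevant compact set is at most $N^{-0.49}$. Let
$$\mathcal W=\big\{(u,y):|u-u_0|<e^{-N^{0.95}},\ \big||y|-1\big|<e^{-N^{0.95}}\big\},\qquad V(x)=\frac{e^{N\theta T(x)}}{|\det\nabla^2H(x)|}.$$
Let $Y_0$ be the sum of $V$ over the critical points in $\mathcal W$. The weighted Kac–Rice formula [AW09, Chapter 6] gives
$$M:=\mathbb EY_0=\int_{\mathcal W}p_{\nabla H(x)}(0)\,\mathbb E\big[e^{N\theta T(x)}\mid\nabla H(x)=0\big]\,dx.$$
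The analogous formula holds for pairs of distinct points. Lemma 2.3 provides the required nondegeneracy.

Apply (2.2) and Lemma 2.2. The components of $\nabla H$ orthogonal to $\mathbb R^{n_0+1}$ and to $y$ have negligible means, and they are uncorrelated with $T$ and with the other components. Therefore
$$M=|\mathcal W|\,(N/2\pi e)^{N/2}e^{N\Theta+O(N^{0.51})}=e^{N\Theta+o(N)},$$
where
$$\Theta=\tfrac12+\min_{s,w}\Big\{\phi\mathsf T_0+\langle w,\mathsf g_0\rangle+s+\tfrac12\big[(J^2-K)\theta^2+(1+K)s^2-L\phi^2+\gamma|w|^2\big]\Big\}.$$
The quadratic form in $(s,w)$ is a variance, and it is positive definite by Lemma 2.3. The minimum is attained at $s_0=-1+O(\delta)$ and $w=-\mathsf g_0/\gamma$. Its value gives $\Theta=\mathcal P(1,\theta_*)+O(\delta)$.

*Step 2: good points.* Call $x$ good if all of the following hold:

- $|1+T(x)-m_*|\le\sqrt\delta$;
- $\log|\det\nabla^2H(x)|\ge N(\Phi(1+T(x))-\delta)$;
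- $\|(\nabla^2H(x))^{-1}\|\le e^{2N^{0.9}}$;
- $\|\nabla^3H\|\le N$ within distance $1$ of $x$.

Let $Y$ be the sum of $V$ over good critical points in $\mathcal W$. We claim that
$$\mathbb E(Y_0-Y)\le Me^{-N^{0.9}/2}.\tag{2.10}$$

Condition on $\nabla H(x)=0$ and tilt by $e^{N\theta T(x)}$. The field remains Gaussian, with smaller covariance and with a mean whose derivatives are bounded. The mean of $T(x)$ is
$$\mathsf T_0+(J^2-K)\theta-L(\theta+s_0)+o(1)=m_*-1+O(\delta).$$
So the first and last conditions fail with probability at most $e^{-cN}$.

By Lemma 2.3, the Hessian is the sum of an independent matrix and a GOE matrix with spectrum of order one. For such a sum, an interval $I$ contains at least $j$ eigenvalues with probability at most $(CN|I|)^j/j!$ [APSSS17, Theorem 2]. Hence, outside an event of probability $Ne^{-N^{0.9}}$, the $j$th smallest singular value satisfies $s_j\ge c\,jN^{-1}e^{-N^{0.9}/j}$ for all $j$. This gives the third condition. It also gives, for each $\eta>0$,
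$$\sum_j\log_+(\eta/s_j)\le C\eta N+o(N).$$

The compression of the Hessian to $(\mathbb R^n\oplus\mathbb Ry)^\perp$ is $1+T$ plus a GOE matrix independent of $(T,\nabla H)$. Apply interlacing and concentration to the logarithm cut off at $\eta$ and at a large constant. For small $\eta$ this gives the second condition, and (2.10) follows.

By (2.5), good points satisfy
$$\max V\le Me^{-N(\Sigma-C\sqrt\delta)}.\tag{2.11}$$
By Taylor's formula, distinct good critical points are at least $e^{-3N^{0.9}}$ apart.

*Step 3: pairs.* For $x,x'\in\mathcal W$, let $q$ be the cosine of the angle between $y$ and $y'$. Let $\Pi(I)$ be the sum of $V(x)V(x')$ over ordered pairs of good critical points with $q\in I$, the diagonal included.

The width of $\mathcal W$ is smaller than any power of the separation. So we may compute the two-point intensity at $u=u'=u_0$ and $|y|=|y'|=1$. In $N-n-2$ directions, the two gradients have variance $1/N$ and correlation $\psi(q)$. By Lemma 2.3, the other directions contribute a factor at most $N^C(1-q)^{-C}$ to the determinant in (2.2).

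Choose the multipliers
$$w=-\frac{\mathsf g_0}{\gamma+\psi_2},\qquad\hat y\pm\hat y'=s_\pm\frac{y\pm y'}{1\pm q},\qquad s_\pm=s_0+\sigma_\pm.$$
Then $s\pm b=s_\pm$ and $|\hat y|^2+\psi\,\hat y\cdot\hat y'=\frac12\sum_\pm a_\pm s_\pm^2$. By Lemma 2.2, the intensity of pairs with overlap $q$ is at most $M^2(1-q)^{-C}e^{N\mathcal E_\delta(q)+CN^{0.51}}$, where
$$\begin{aligned}2\Theta+\mathcal E_\delta={}&1-\tfrac12\log(a_+a_-)+2\big(\phi\mathsf T_0+\langle w,\mathsf g_0\rangle+s\big)+(J^2-K)\theta^2\\&+\tfrac12\sum_\pm(a_\pm+K)s_\pm^2+(\psi'-K)(\theta+s_-)^2-(1+q)L\phi^2+(\gamma+\psi_2)|w|^2.\end{aligned}$$

We have $\mathcal E_\delta(0)=0$. We also have $\mathcal E_\delta'(0)=0$, because $a_++a_--2$, $\bar\sigma$, $\psi_2$ and $\psi'-K-Lq$ are all $O(q^2)$. Substituting $s_0=-1$, $\mathsf T_0=K-pL$ and $|\mathsf g_0|^2=\gamma^2d$ turns $\mathcal E_\delta$ into $\mathcal E$. Thus $\mathcal E_\delta\to\mathcal E$ in $C^2[-\frac12,1]$ as $\delta\to0$. By (A), $\mathcal E_\delta\le-cq^2$ on $[0,1]$ for small $\delta$.

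The factor $(1-q)^{-C}$ matters only near $q=1$, where it is $e^{o(N)}$ by separation. The diagonal is controlled by (2.11). We obtain
$$\mathbb E\,\Pi[-N^{-1},1]\le M^2e^{CN^{0.51}},\qquad\mathbb E\,\Pi[N^{-0.1},1]\le M^2e^{-cN^{0.8}}.\tag{2.12}$$

Negative overlaps need no estimate. The kernel $q$ is positive semidefinite, so for every $t>0$,
$$Y^2\le\sum_{x,x'}V(x)V(x')(1+q/t).\tag{2.13}$$
Taking $t=1/N$ gives $\mathbb EY^2\le M^2e^{CN^{0.51}}$.

*Step 4: conditioning on low degrees.* Let $\mathcal G$ be generated by the parts of degree at most $13$, and put $Z=\mathbb E[Y_0\mid\mathcal G]$. By (2.10) and the Paley–Zygmund inequality for $\mathbb E[Y\mid\mathcal G]$,
$$\mathbb P(Z\ge M/4)\ge e^{-CN^{0.51}}.$$
Let $\mathcal S$ be the event that the low-degree parts of $\nabla H$ and $T$ are bounded by a large constant on $\mathcal W$. Its complement has probability at most $e^{-N}$.

By (2.2) and Lemma 2.3, $Z$ is the integral of an exponential. Up to an additive constant, the exponent is $N$ times a quadratic polynomial, with bounded coefficients, in those low-degree parts. A Cameron–Martin shift of norm $N^{0.26}$ moves them by $O(N^{-0.24})$. Starting from $\mathcal S$, it therefore changes $\log Z$ by $O(N^{0.76})$. Gaussian isoperimetry, applied to $\mathcal S\cap\{Z\ge M/4\}$, shows that w.h.p.
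$$Z\ge Me^{-CN^{0.76}}.$$

Combine this with (2.10), (2.12) and Markov's inequality. W.h.p.,
$$\mathbb E[Y\mid\mathcal G]=(1-o(1))Z,\qquad\mathbb E\big[\Pi[N^{-0.1},1]\mid\mathcal G\big]\le Z^2/N.$$

For $|q|\le N^{-0.09}$, the parts of degree $>13$ of $(\nabla X,T)$ at the two points have cross-covariance of norm $O(q^{12}/N)$. On $\mathcal S$, use the one-point minimizers in (2.2). The conditional two-point intensity is then at most $e^{O(Nq^{12})}=1+o(1)$ times the product of the one-point intensities.

Now (2.13) with $t=N^{-0.09}$ gives
$$Y^2\le(1+N^{-0.01})\,\Pi[-t,t]+(1+N^{0.09})\,\Pi[N^{-0.1},1].$$
Hence $\mathbb E[Y^2\mid\mathcal G]\le(1+o(1))Z^2$ w.h.p. By Chebyshev's inequality, $Y\ge Z/2=Me^{-o(N)}$ w.h.p.

Finally, (2.11) gives $\mathrm{Crt}_N\ge Y/\max V\ge e^{N(\Sigma-C\sqrt\delta)}$. Letting $\delta\to0$ completes the proof. ∎

## 3 The stability condition for structure functions in $\mathcal D_\infty$

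We begin with two simplifications. Let $q\in[0,1]$ and $\xi=(\psi+Kq)/(1+K)$, so that $\xi\le q$. We have $0\le\sigma_-\le p$ and $\bar\sigma=\sigma_-\xi/(1+\xi)\le\sigma_-q/(1+q)$. Hence
$$\bar\sigma^2+q(p-\bar\sigma)^2=\frac{p^2q}{1+q}+(1+q)\Big(\frac{pq}{1+q}-\bar\sigma\Big)^2\ge\frac{p^2q+q^2(p-\sigma_-)^2}{1+q}.$$
Since $K\le a_+\le1\le a_-$, (2.4) yields
$$\mathcal E\le-\frac{1-K^2}4\sigma_-^2+\Big(\psi'-K-\frac{Lq^2}{1+q}\Big)(p-\sigma_-)^2-\frac{Lp^2(q-\psi)}{(1+q)(\gamma+\psi_2)}.\tag{3.1}$$
Next, $\Delta_1=0$ and
$$\frac{d\Delta_\rho}{d\rho}=\frac{\rho-v(\rho)}{1-K_\rho}\Big(F_4(\rho)+\frac{F_3(\rho)^2}{1-K_\rho}\Big).\tag{3.2}$$

**Theorem 3.1.** Assumption 2, and hence the conclusion of Theorem 2.4, holds in each of the following cases.

(a) $D$ satisfies Assumption 1 and $\mu<\mu_c$ is close enough to $\mu_c$.

(b) $D$ satisfies Assumption 1 and $\mu$ is small enough.

(c) $D'(r)=(1+r)^{-\alpha}$ with $|\alpha-1|<\alpha_0$, and $\mu\in(0,\mu_c)$ is arbitrary. Here $\alpha_0>0$ is an absolute constant.

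*Proof.* (a) As $\mu\uparrow\mu_c$, we have $r_*\to0$ and $\gamma\asymp r_*$. On compact sets, $F_4=O(\gamma^2)$, $F_3=2\gamma+O(\gamma^2)$ and $F_2(r)=1+\gamma(1-2r)+O(\gamma^2)$. Consequently
$$p=\gamma/2+O(\gamma^2),\qquad\sigma_-=pq(1+O(\gamma)),\qquad\psi'-K=Lq+O(\gamma^2q^2).$$
Since $\psi_2\le\gamma q^2$,
$$\frac{q-\psi}{\gamma+\psi_2}\ge\frac{q(1-q)}{1+q^2}\ge q(1-q)^2.$$
So (3.1) gives $\mathcal E\le-\gamma^3q^2/8+O(\gamma^4q^2)$, which is (A).

For (B), let $x=\rho-1\in(0,4]$. Up to factors $1+O(\gamma)$, and using (3.2) for $\Delta_\rho$,
$$1-a_\rho=\gamma x,\qquad|\sigma_\rho|=\frac{\gamma x}2,\qquad\Lambda_\rho=\frac{2\gamma x(1+x)}{1+2x},\qquad\Delta_\rho=\frac{2\gamma x^2}{1+2x}.$$
Thus $p\Delta_\rho-2\Lambda_\rho|\sigma_\rho|=-\gamma^2x^2(1+O(\gamma))<0$. For $x\ge4$, monotonicity gives $1-a_\rho\ge3\gamma$. The left side of (B) is then at most $\gamma^2(1-K_\rho)$. By (2.4), the right side is at least $\frac98\gamma^2(1-K_\rho)$.

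(b) As $\mu\to0$, we have $r_*\to\infty$. For $j\ge2$ and $r>0$, dominated convergence gives
$$F_j(r)=\frac{\int t(r_*t)^{j-1}e^{-r_*rt}\nu(dt)}{D'(0)-D'(r_*)}\to0.$$
So $\mathcal E\to\frac12\log(1-q^2)$ in $C^2[0,q_0]$ for each $q_0<1$. As $\mathcal E(0)=\mathcal E'(0)=0$, this gives (A) on $[0,q_0]$.

On $[q_0,1]$, use $\psi'\le a_-$, $0\le p-\sigma_-\le2/a_-$ and $G(a_-,K)\ge\frac12\log a_--1$. They give
$$\mathcal E\le5+L-\tfrac12\log a_-(q_0).$$
Since $a_-(q_0)\to1/(1-q_0)$, this is negative for $q_0$ near $1$.

For (B), equation (3.2) and the bound $\Delta_\rho\le K$ give $\Delta_\rho\le o(1)\min\{(\rho-1)^2,1\}$. On the other hand, $1-a_\rho\ge\gamma(\rho-1)/\rho$. So (B) follows from (2.4).

(c) First let $\alpha=1$. Then
$$\psi=\frac{Kq}{1-\gamma q},\qquad J^2=\frac1K,\qquad L=2K\gamma,\qquad p=\frac\gamma{1+K^2}.$$
Put $k=(1-\frac{K\gamma q}{1+K})^{-1}$. Direct computation gives
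$$\sigma_-=\frac{k\gamma q}{1+K},\qquad p-\sigma_-=kp(1-q),\qquad1-\psi=\frac{1-q}{1-\gamma q},\qquad\frac{q-\psi}{\gamma+\psi_2}=\frac{q(1-\psi)}{1+q\psi}.$$
The last two terms of (3.1) therefore equal $Lp^2k^2q\,\mathcal X/(1+q)$, where
$$\mathcal X=(1-\psi)\Big[(1+q)\Big(1-\frac{q+\psi}2\Big)-\frac{k^{-2}}{1+q\psi}\Big]-q(1-q)^2.$$
Now $k^{-2}/(1+q\psi)\ge1-q\psi-2K\gamma q/(1+K)$, and $q-\psi\le\gamma q$. With $t=1-q$, these give
$$\frac{(1+K)\mathcal X}q\le(1+K)\Big(\frac{\gamma t}2-t^2\Big)+2K\gamma\le\frac t2-t^2+\frac12.$$
We also have $(1+K^2)^2/(8K)\ge3/8$. Inserting these bounds in (3.1),
$$\mathcal E\le\frac{Lp^2k^2q^2}{(1+K)(1+q)}\Big[\frac t2-t^2+\frac12-\frac38(2-t)\Big].$$
The bracket equals $\frac78t-t^2-\frac14$, which is at most $-\frac{15}{256}$. This proves (A).

For (B), write $a=a_\rho=1/(1+\gamma(\rho-1))$. Then $K_\rho=Ka^2$, and
$$|\sigma_\rho|=\frac{1-a}{a(1+Ka)},\qquad\Lambda_\rho=\frac{2Ka^2(1-a)(1-Ka)}{1-Ka^2},\qquad\Delta_\rho=K(1-a)^2\Big(1+\frac{2a}{1-Ka^2}\Big).$$
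Since $p\le\gamma\le1-Ka$, we get $p\Delta_\rho-2\Lambda_\rho|\sigma_\rho|\le pK(1-a)^2$. The prefactor in (B) is at most $\gamma$. By (2.4), the right side of (B) is at least $\gamma(1-a)^2/(2(1+K)^2)$. It remains to note that
$$2pK(1+K)^2=4K\gamma\,\frac{(1+K)^2}{2(1+K^2)}<1.$$

Now let $\alpha$ be near $1$. The arguments for (a) and (b) are uniform for $\alpha\in[\frac12,2]$, so we may restrict $\mu/\mu_c$ to a compact subset of $(0,1)$. There (B) holds for all $\rho\ge\rho_0$, with $\rho_0$ uniform, because its left side is at most $1$ while its right side tends to infinity.

The function $\mathcal E/q^2$ extends continuously to $q\in[0,1]$. The difference of the two sides of (B), divided by $(\rho-1)^2$, extends continuously to $\rho\in[1,\rho_0]$. Both are jointly continuous in all parameters, and we have shown that they have the required strict sign at $\alpha=1$. Compactness finishes the proof. ∎

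**Example 3.2.** For $D(r)=\log(1+r)$, we have $\mu_c^2=2$ and $K=J^{-2}$. With $\lambda=\log J^2$, (1.2) becomes $\Sigma=(\lambda-\tanh\lambda)/2$. The typical index is given by $\zeta=\cosh(\lambda/2)/\cosh\lambda$. The interval of exponents in Theorem 3.1(c) contains both isotropic fields with short-range correlations ($\alpha>1$) and non-isotropic fields with long-range correlations ($\alpha<1$).

**Remark 3.3.** Assumption 2 is not automatic. Its consequence (2.9) fails when $p$ is close to $1$ while $\gamma$, $L$ and $F_4(1)$ are small and of the same order. This happens, at intermediate $\mu$, for suitable measures $\nu$ with three widely separated atoms. We expect replica symmetry breaking to change the formula in such cases, but we do not prove this. For other specific fields at intermediate $\mu$, such as $D(r)=1-e^{-r}$, Theorem 2.4 reduces (1.2) to the inequalities (A) and (B), which we have not verified.
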